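\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Free}{\operatorname{Free}}
\newcommand{\hor}{\mathsf{hor}}
\newcommand{\ver}{\mathsf{ver}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{Boundedness of NLC-width and clique-width is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much work has gone into determining which classes defined by finitely many forbidden induced subgraphs have bounded NLC-width, or equivalently bounded clique-width. We prove that no algorithm can decide this from the list of forbidden graphs. When the width is bounded, no computable function of the list bounds it. The proof also gives a finitely defined class whose rank-width is unbounded but at most logarithmic.
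\end{abstract}

\section{Introduction}

The NLC-width of Wanke~\cite{Wanke} and the clique-width of Courcelle \emph{et al.}~\cite{CER} differ by a factor of at most two~\cite{Johansson}, and are bounded on the same classes as rank-width~\cite{OS}. On such a class, every monadic second-order property can be tested in polynomial time~\cite{CMR,OS}. So can isomorphism: Limouzy, de Montgolfier and Rao~\cite{LMR} proved this for NLC-width two, and Grohe and Schweitzer~\cite{GS} for every fixed width.

To use these results one has to know that the width is small. For a single graph, NLC-width two can be recognised in $O(n^2m)$ time~\cite{LMR}, while clique-width at most $92$ was recently shown to be NP-complete~\cite{ParaNP}. For a class, the standard question is the following: given a finite set $\cF$ of graphs, is the width bounded on the class $\Free(\cF)$ of graphs with no induced subgraph in $\cF$? The answer is known for one forbidden graph, and for two forbidden graphs in all but a few cases~\cite{DP,DJP}. Longer lists are studied case by case, sometimes by computer~\cite{RT}. For tree-width, Lozin and Razgon~\cite{LR} found a simple decidable criterion which covers every finite list.

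In this paper we show that there is no such criterion for NLC-width or clique-width: the question is undecidable. To our knowledge, its decidability was open.

We reduce from a tiling problem, as Braunfeld~\cite{Braunfeld} did for the joint embedding property. The difficulty is that our classes are closed under vertex deletion. A grid with large holes still has large width, but no longer has to be correctly tiled. So we do not represent tiles by vertices. We put the vertices on a line, and define adjacency by two hierarchies of intervals, shifted against each other as in the one-third trick of harmonic analysis. The intervals form a tessellation of the hyperbolic plane. Large width can only occur where the vertices are dense, and there all the tiles above them can be read. Bonnet and Duron~\cite{BD} also used a hierarchy on a line to obtain graphs of logarithmic clique-width.

Section~\ref{sec:class} associates a class of $2$-labelled graphs with every tile set. Section~\ref{sec:dec} shows that a graph of this class either has a decomposition of small width or contains a large tiling. Section~\ref{sec:undec} removes the labels and concludes.

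\section{Preliminaries}

Graphs are finite and simple. For a graph $G=(V,E)$ and $X\subseteq V$, let $\nu(X)$ be the number of distinct sets $N(x)\setminus X$ with $x\in X$. Ranks are taken over $GF(2)$.

\paragraph{NLC-$k$ classes.}
A graph is NLC-$k$ if it can be built from single vertices with labels in $\{1,\dots,k\}$ by two operations. The first, $G_1\times_S G_2$, takes the disjoint union and joins $u\in V(G_1)$ to $v\in V(G_2)$ whenever their pair of labels is in $S$. The second applies a function to all labels. The \emph{NLC-width} is the least such $k$. A \emph{decomposition} of $G$ is a family of \emph{parts} obtained by splitting $V$ in two, recursively, down to single vertices. The \emph{rank-width} is the least $k$ for which there is a decomposition such that the adjacency matrix between each part and its complement has rank at most $k$.

\begin{lemma}\label{lem:nlc}
If $G$ is NLC-$k$ and has $n\ge2$ vertices, then some $X$ with $n/3\le|X|\le2n/3$ has $\nu(X)\le k$. If $G$ has a decomposition whose parts all have $\nu\le k$, then $G$ is NLC-$2k$.
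\end{lemma}
\begin{proof}
For the first claim, take the vertex set of a suitable subexpression. For the second, label the vertices of each part by their neighbourhoods outside it, using disjoint sets of labels for two parts which are about to be joined.
\end{proof}

\paragraph{Tilings.}
A \emph{$q$-ary tile set} $\cT$ is a finite set $T$ with relations $\hor\subseteq T^2$ and $\ver\subseteq T^{q+1}$. A \emph{tiling of depth $d$} puts a tile at each place $(n,k)$, with $0\le n\le d$ and $0\le k<q^n$. The tiles at $(n,k),(n,k+1)$ must satisfy $\hor$, and those at $(n,k),(n+1,qk),\dots,(n+1,qk+q-1)$ must satisfy $\ver$, whenever these places exist. The tile set is \emph{solvable} if it has tilings of every depth. By K\H{o}nig's lemma it then has a tiling of infinite depth.

\begin{theorem}[Kari~\cite{Kari}, see also Margenstern~\cite{Margenstern}]\label{th:kari}
It is undecidable whether a binary tile set is solvable.
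\end{theorem}

Kari states this for the whole binary tessellation of the hyperbolic plane, which is equivalent by compactness. The result also holds for $q=8$. Take as new tiles the binary tilings of depth $3$. Two of them are horizontally compatible if they match in every row, and the vertical relation says that the bottom row of a tile lists the roots of its eight children. From now on, $q=8$.

\paragraph{Layered graphs.}
A \emph{layered graph} is a graph whose vertex set is partitioned into two \emph{layers} $A$ and $B$. For $a\in A$ and $b\in B$, we write $a\prec b$ if they are adjacent and $b\prec a$ otherwise. A \emph{link} is an edge inside $A$ or a non-edge inside $B$. For disjoint sets $X$ and $Y$, let $\rk(X,Y)$ be the rank of the matrix of links between $X$ and $Y$. It is the sum of the ranks in the two layers. An inequality between sets, such as $X\prec Y$ or $X<Y$, means that it holds between all their elements.

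\section{The class of a tile set}\label{sec:class}

\subsection{Cells and drawings}

For integers $j$ and $n$, the interval $8^{-n}[j,j+1)$ is an \emph{$A$-cell} and $8^{-n}[j+\frac37,j+1+\frac37)$ is a \emph{$B$-cell}. Since $8\cdot\frac37=3+\frac37$, every cell is the union of eight cells of the same kind, its \emph{children}, numbered $1,\dots,8$ from left to right. We write $|U|$ for the length of a cell $U$.

Let $x,y\in[0,1)$ be distinct. We write $x\sim_A y$ if they lie in consecutive children of the smallest $A$-cell containing both. Now let $\theta$ assign a bit to every $B$-cell, and let $U$ be the smallest $B$-cell containing $x$ and $y$. We write $x\sim_B y$ if they lie in consecutive children of $U$, or if they lie in children $3$ and $6$ and $\theta(U)=1$. Each relation is constant between two disjoint cells of its kind.

\begin{definition}[Drawing]
A \emph{drawing} of a layered graph is an injection $f:V\to[0,1)$, together with a function $\theta$ and a sign $+$ or $-$ for every vertex, such that:
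\begin{enumerate}
\item for $a\in A$ and $b\in B$, we have $a\prec b$ iff $f(a)<f(b)$;
\item $u,v\in A$ are linked iff they have opposite signs and $f(u)\sim_A f(v)$;
\item $u,v\in B$ are linked iff they have opposite signs and $f(u)\sim_B f(v)$.
\end{enumerate}
An \emph{$A$-drawing} only has to satisfy 1 and 2, and a \emph{$B$-drawing} only 1 and 3. A drawing of a set of vertices is a drawing of the layered graph it induces.
\end{definition}

We often use the following remark.
\begin{quote}
$(*)$ The vertices of a layer drawn in one cell of that layer have at most two different sets of linked vertices outside this cell, one for each sign.
\end{quote}

\begin{lemma}\label{lem:path}
Let $\sim$ be $\sim_A$ or $\sim_B$. Let $x_1<\dots<x_k$, with $k\ge3$, satisfy $x_i\sim x_{i+1}$ and $x_i\not\sim x_{i+2}$ for all $i$. Then these points lie in distinct children of one cell. For $\sim_A$, the children are consecutive.
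\end{lemma}
\begin{proof}
Take the smallest cell containing all the points. If a child contains two of them, then a point just before or just after those of this child is related to one of them and not to another. This is impossible.
\end{proof}

We fix $\eps=10^{-4}$ and $R=2\cdot10^5$.

\begin{lemma}\label{lem:short}
Let $X,Y\subseteq A$ with $\rk(X,Y)\ge R$, and let $f$ be an $A$-drawing with $f(X)\le z\le f(Y)$. Suppose that one of $f(X)$, $f(Y)$ lies within distance $D$ of $z$. Then some link between $X$ and $Y$ is drawn inside an $A$-cell which contains $z$ and has length at most $\eps D$. The same holds for $B$.
\end{lemma}
\begin{proof}
Say that $f(Y)$ is within distance $D$. Let $U\ni z$ be the cell with $\eps D/8<|U|\le\eps D$. The vertices of $Y$ outside $U$ lie in at most $8/\eps$ cells of length $|U|$, none of which meets $f(X)$. If there is no link between $X$ and $Y$ inside $U$, then $(*)$ gives $\rk(X,Y)\le2+16/\eps<R$.
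\end{proof}

We call such a link \emph{short}. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:half}
There is a constant $h_1$ such that, if every set of at most $h_1$ vertices of a layered graph has a drawing, then the whole graph has an $A$-drawing and a $B$-drawing which induce the same linear order on $V$.
\end{lemma}

Let $h_0=\max(h_1,1000R)$. A layered graph is \emph{locally drawable} if every set of at most $h_0$ vertices has a drawing.

\subsection{Probes and scans}

A drawing is far from unique. In particular, the graph may determine neither the signs nor the order inside a layer. We now describe configurations which mean the same in all drawings.

\begin{definition}[Probe]
A \emph{probe} at a vertex $v$ is a pair of sets $X\prec v\prec Y$ in the other layer, its two \emph{halves}, with $|X|=|Y|=\rk(X,Y)=R$. Its \emph{links} are the links between $X$ and $Y$.

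Let $(X,Y)$ and $(X',Y')$ be probes at vertices $v$ and $v'$ of the same layer, with $Y\prec v'$ and $v\prec X'$. They are \emph{joined} if, for every link $e$ of the first and every link $e'$ of the second, an end of $e$ is linked to an end of $e'$. They are \emph{apart} if this holds for no pair $e,e'$.
\end{definition}

\begin{lemma}\label{lem:read}
Let $v,v'\in B$ have probes as above which are joined or apart. In every drawing, $f(v)<f(v')$, and $f(v)\sim_Af(v')$ iff the probes are joined. The same holds with $A$ and $B$ exchanged.
\end{lemma}
\begin{proof}
The sets $Y$ and $X'$ are drawn between $f(v)$ and $f(v')$. Lemma~\ref{lem:short}, with $D=f(v')-f(v)$, gives short links in two disjoint cells containing $f(v)$ and $f(v')$. Each of these links has one end of each sign. So an end of one is linked to an end of the other iff the two cells are related.
\end{proof}

\begin{definition}[Scan]
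Let $r\ge1$ and $N=8^r$. A \emph{scan of order $r$} is a sequence
\[b_0\prec a_1\prec b_1\prec a_2\prec\dots\prec a_{2N-1}\prec b_{2N-1}\]
with $a_k\in A$ and $b_k\in B$, and a probe at each of these vertices. Any two probes at vertices of the same layer must be joined or apart, subject to the following conditions.
\begin{itemize}
\item[(S1)] Let $k\ne l$ be both smaller than $N$ or both at least $N$. The probes at $b_k$ and $b_l$ are joined iff, at the most significant place where $k$ and $l$ differ in base $8$, their digits differ by one.
\item[(S2)] Let $j$ be a multiple of $8$ with $0<j<2N$. In the sequence $a_{j-4},\dots,a_{j+3}$, consecutive probes are joined, and probes whose indices differ by two are apart.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:scan}
For every drawing of a scan there are two adjacent $A$-cells $[x,x+N\ell)$ and $[x+N\ell,x+2N\ell)$ such that $f(b_k)\in[x+k\ell,x+(k+1)\ell)$ for all $k$. For $4\le k\le2N-5$, the points $f(a_k)$ and $x+k\ell$ lie in the same $B$-cell of length $\ell$.
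\end{lemma}
\begin{proof}
Let $j$ be as in (S2). By Lemmas~\ref{lem:path} and~\ref{lem:read}, the vertices $b_{j-8},\dots,b_{j-1}$ are drawn in the eight children of an $A$-cell $M$. Likewise $b_j,\dots,b_{j+7}$ give an $A$-cell $M'$, and $a_{j-4},\dots,a_{j+3}$ give a $B$-cell $P$.

Each of $M$ and $M'$ contains three consecutive vertices of the last sequence, so it is longer than a child of $P$. Conversely, $P$ contains $b_{j-3},\dots,b_{j+2}$, so it is longer than a child of $M$ or of $M'$. Lengths are powers of $8$, hence $|M|=|P|=|M'|$. As $M$ and $M'$ are distinct and both meet $P$, they are adjacent. This determines $P$, and hence the cells of the $a_k$. Letting $j$ vary, we get the stated positions for some $x$ and $\ell$.

Finally $b_0,b_{N/8},\dots,b_{6N/8},b_{N-1}$ are drawn in the eight children of an $A$-cell. This cell contains $[x,x+N\ell)$, and its children are shorter than $N\ell$. So it is $[x,x+N\ell)$. The second half is treated in the same way.
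\end{proof}

\subsection{Encoding the tiles}

The \emph{bit} of an $A$-cell $U=[x,x+\lambda)\subseteq[0,1)$ is $1$ if $x+\frac6{64}\lambda\sim_B x+\frac9{64}\lambda$, and $0$ otherwise. These two points lie in children $3$ and $6$ of the $B$-cell of length $\lambda/8$ which starts at $x+3\lambda/56$. So the bit of $U$ is the value of $\theta$ on this $B$-cell. Different $A$-cells give different $B$-cells, hence the bits can be chosen freely.

Let $\cT$ be a tile set. Choose $m$ with $8^m\ge|T|$, give the tiles distinct binary codes of length $8^m$, and let $r=m+3$. The \emph{word} of an $A$-cell is the sequence of bits of its $8^m$ descendants $m$ levels below.

A scan of order $r$ \emph{shows} a bit for each pair $(e,i)$ with $0\le e\le r-2$ and $0\le i<2\cdot8^e$. With $u=8^{r-e-2}$, this bit is $1$ iff the probes at $a_{(64i+6)u}$ and $a_{(64i+9)u}$ are joined. By Lemmas~\ref{lem:read} and~\ref{lem:scan}, in every drawing these are the bits of the descendants, $e$ levels below, of the two cells of the scan. The bits shown for $e=m$ form two words $t_0,t_1$, and those for $e=m+1$ form sixteen words $s_0,\dots,s_{15}$. The scan is \emph{legal} if all these words are codes of tiles, with $(t_0,t_1)\in\hor$ and $(t_0,s_0,\dots,s_7),(t_1,s_8,\dots,s_{15})\in\ver$.

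\begin{definition}[Class of a tile set]
$\cK(\cT)$ is the class of locally drawable layered graphs in which every scan of order $r$ is legal.
\end{definition}

This class is defined by finitely many forbidden induced layered subgraphs, and their list is computable from $\cT$. Indeed, the graphs which express local drawability form one fixed list, independent of $\cT$. An illegal scan has at most $4\cdot8^r(2R+1)$ vertices, and is recognised by inspection.

\begin{lemma}\label{lem:lower}
For every $\theta$, the graphs having a drawing with this $\theta$ have unbounded NLC-width.
\end{lemma}

The proof is in the appendix.

\begin{theorem}\label{th:unbounded}
If $\cT$ is solvable, then $\cK(\cT)$ has unbounded NLC-width.
\end{theorem}
\begin{proof}
Take a tiling of infinite depth. Choose $\theta$ so that the word of $8^{-n}[k,k+1)$ is the code of the tile at $(n,k)$. Every graph having a drawing with this $\theta$ is in $\cK(\cT)$, and Lemma~\ref{lem:lower} applies.
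\end{proof}

\section{Decomposition of locally drawable graphs}\label{sec:dec}

In this section $G$ is locally drawable. We fix an $A$-drawing $g$, a $B$-drawing $g'$ and their common order $<$, given by Lemma~\ref{lem:half}. Induced subgraphs inherit them. An \emph{interval} is a set of consecutive vertices. A vertex $v$ \emph{belongs} to an $A$-cell if $g(v)$ does, and to a $B$-cell if $g'(v)$ does. The letter $f$ denotes a drawing of a small set of vertices. Every set that we draw has at most $1000R$ vertices, so $f$ exists.

If $Z$ is a vertex, an interval or an $A$-cell, let $\alpha(Z)$ be the rank between the vertices of $A$ before $Z$ and the vertices of $A$ after $Z$. Define $\beta(Z)$ in the same way for $B$. By $(*)$, for $A$-cells $U$ and $U'$:
\begin{itemize}
\item[(R1)] If $U'$ is a child of $U$, then $\alpha(U)\le\alpha(U')\le\alpha(U)+14$.
\item[(R2)] If $Z$ is a vertex or a cell inside $U$, then $\alpha(U)\le\alpha(Z)$. The rank between the vertices of $A\cap U$ before $Z$ and those after $Z$ is at least $\alpha(Z)-\alpha(U)-4$.
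\item[(R3)] The last vertex $a$ of $A\cap U$ has $\alpha(a)\le\alpha(U)+2$.
\end{itemize}
The same holds for $B$ and $\beta$.

\subsection{Decomposition into intervals}

\begin{lemma}\label{lem:cheap}
If an interval $J$ meets $A$, then some $a\in A\cap J$ has $\alpha(a)\le\alpha(J)+16$. The same holds for $B$ and $\beta$.
\end{lemma}
\begin{proof}
Assume $|A\cap J|\ge2$, and take the smallest cell containing $A\cap J$. Let $a$ be the last vertex of $A\cap J$ in the first child which meets $A\cap J$. By $(*)$, the vertices of $A\cap J$ before $a$ add at most $2$ to the rank, and those after $a$ add at most $14$.
\end{proof}

\begin{lemma}\label{lem:cross}
If $X_1<X_2<X_3<X_4$, then $\rk(X_1,X_3)<2R$ or $\rk(X_2,X_4)<2R$.
\end{lemma}
\begin{proof}
Otherwise, pass to subsets of size $R$ such that both ranks are $R$ and each of the two pairs lies in a single layer. If the layer is the same for both, use $g$ or $g'$. If not, use a drawing of these $4R$ vertices. In both cases the four sets are drawn in order. Let $D_i$ be the diameter of the image of $X_i$. A short link between $X_1$ and $X_3$ passes over $X_2$, so $D_2\le\eps D_3$ by Lemma~\ref{lem:short}. Symmetrically $D_3\le\eps D_2$, a contradiction.
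\end{proof}

\begin{definition}[Solid graph]
Let $C\ge100R$ be an integer. The graph is \emph{$C$-solid} if it has five consecutive non-empty intervals $J_1,\dots,J_5$ such that $\alpha(J_i)+\beta(J_i)<2R$ for all $i$, and $\alpha(v)+\beta(v)\ge C$ for every vertex $v$ in their union.
\end{definition}

\begin{lemma}\label{lem:split}
Let $K=2C+36R$. If no induced subgraph of $G$ is $C$-solid, then $G$ has NLC-width at most $2^{K+2}$ and rank-width at most $K+2$.
\end{lemma}
\begin{proof}
Let $\rho(X)=\rk(X,V\setminus X)$. If $X$ is an interval, the adjacency matrix between $X$ and $V\setminus X$ is the matrix of links plus a matrix whose rows depend only on the layer. So its rank is at most $\rho(X)+2$, and $\nu(X)\le2^{\rho(X)+1}$. By Lemma~\ref{lem:nlc}, it is enough to split every interval $X$ with $|X|\ge2$ and $\rho(X)\le K$ into two intervals with $\rho\le K$. If $\rho(X)<K$, we split off the first vertex. So let $\rho(X)=K$.

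Let $L$ and $L'$ be the sets of vertices before and after $X$, and let $\mu(Y)=\rk(Y,L\cup L')$. For every split of $X$ into $X_1<X_2$ we have
\begin{equation}\label{eq:add}
\mu(X_1)+\mu(X_2)\le K+8R.
\end{equation}
Indeed, otherwise the two row spaces share a subspace of dimension $8R$. Its restriction to $L$ or to $L'$, say to $L$, has dimension at least $4R$. So $L$ splits into $L_1<L_2$ such that both restrictions have dimension at least $2R$. Then $\rk(L_1,X_1)$ and $\rk(L_2,X_2)$ are at least $2R$, against Lemma~\ref{lem:cross}.

By symmetry, assume $\rk(X,L)\ge K/2=C+18R$. For $0\le j\le5$, choose a prefix $X^j$ of $X$ with $\rk(X^j,L)=C+8R+2Rj$. Consider a split with $X^0\subseteq X_1\subseteq X^5$, and let $s=\rk(X_1,X_2\cup L')$. Then $\rho(X_1)\le C+18R+s$, and $\rho(X_2)\le K-C+s$ by~\eqref{eq:add}. If $s\le C$, then $\rho(X_1)<K$ and $\rho(X_2)\le K$, and we have the required split.

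Otherwise $s>C$ for all these splits. Let $J_j=X^j\setminus X^{j-1}$. In $G-L$, every vertex $v$ of $J_1\cup\dots\cup J_5$ has $\alpha(v)+\beta(v)\ge C$. Since $\rk(L,J_j)\ge2R$, Lemma~\ref{lem:cross} shows that the rank between $X^{j-1}$ and the vertices after $J_j$ is less than $2R$. So $G-L$ is $C$-solid, a contradiction.
\end{proof}

\subsection{Landmarks in a solid graph}

Until Theorem~\ref{th:bounded}, $G$ is $C$-solid and $J=J_1\cup\dots\cup J_5$.

\begin{definition}[Landmarks and atoms]
A \emph{landmark} is a vertex $b\in B\cap J$ with $\beta(b)\le C/4$. An $A$-cell $U$ is \emph{shallow} if $\alpha(U)\le C/2$. An \emph{atom} is a maximal $A$-cell which is not shallow. \emph{Co-landmarks} and \emph{co-atoms} are defined by exchanging the layers.
\end{definition}

A landmark $b$ has $\alpha(b)\ge3C/4$, so it belongs to an atom. Atoms have $\alpha\le C/2+14$ by (R1). Hence, by (R2), $b$ has a probe inside its atom. We fix one such probe, and do the same for co-landmarks. \emph{Whenever we draw a landmark or a co-landmark, we also draw its probe.}

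Two landmarks $b,b'$ are \emph{related} if $g(b)\sim_Ag(b')$. If they are in different atoms, their probes are joined or apart according to whether they are related. So Lemma~\ref{lem:read} gives:
\begin{itemize}
\item[(F)] If $b<b'$ are landmarks in different atoms, then every drawing has $f(b)<f(b')$, and $f(b)\sim_Af(b')$ iff $b$ and $b'$ are related.
\end{itemize}
An atom which meets a shallow cell lies inside it. So (F) applies whenever a shallow cell contains exactly one of $b,b'$, or lies between them.

\begin{lemma}\label{lem:close}
Let $y$ be a landmark with $\beta(y)\le C/8$. Let $b<b'$ be landmarks in different atoms, with $y\le b$ or $b'\le y$. Suppose that no landmark strictly between $b$ and $b'$ has $\beta\le\beta(y)+2R$. Then there is a set $W$ of at most $9R$ vertices, containing $y,b,b'$ and their probes, such that every drawing of a superset of $W$ satisfies
\[f(b')-f(b)\le\tfrac1{1000}\operatorname{dist}\bigl(f(y),[f(b),f(b')]\bigr).\]
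\end{lemma}
\begin{proof}
Say $y\le b$. Let $I$ be the interval from the first vertex of $A$ after $b$ to the last vertex of $A$ before $b'$. We claim that $\beta(I)>\beta(y)+R$. If $I$ meets $B$, this follows from Lemma~\ref{lem:cheap} and the hypothesis. If not, $\beta(I)=\beta(a)$, where $a\in I$ is the last vertex of $A$ in the atom of $b$. By (R3) and solidity, $\beta(a)\ge C/2-16$, and the claim follows.

So there are sets $X,Y\subseteq B$ with $y<X<I<Y$ and $|X|=|Y|=\rk(X,Y)=R$. Let $W$ consist of $X$, $Y$, and $y,b,b'$ with their probes. Take a drawing, and let $\Delta=f(b')-f(y)$.

The right half of the probe at $y$ is drawn between $f(y)$ and $f(b')$. By Lemma~\ref{lem:short}, a vertex of its left half is drawn after $f(y)-\eps\Delta$. This vertex is in $A$ and precedes $b$ and $X$. Hence $b$, $X$ and $W\cap I\cap A$ are drawn in $[f(y)-\eps\Delta,f(b')]$, an interval of length at most $2\Delta$.

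Now apply Lemma~\ref{lem:short} three times with $D=2\Delta$. The probes at $b$ and $b'$ give vertices $x,x'\in I\cap A$ drawn within $2\eps\Delta$ of $f(b)$ and $f(b')$ respectively. A short link between $X$ and $Y$ passes over both $x$ and $x'$. Therefore $f(b')-f(b)\le6\eps\Delta$, which implies the stated bound.
\end{proof}

We call $W$ a \emph{witness} for $b,b'$. The last hypothesis of the lemma always holds for consecutive landmarks.

\subsection{Good cells}

\begin{definition}[Good cell]
An $A$-cell $U$ is \emph{$t$-inner} if $\alpha(U)\le t$, there are landmarks before and after $U$, and $U$ contains a landmark $y$ with $\beta(y)\le t$. It is \emph{$t$-good} if moreover its first and last landmarks belong to distinct, non-consecutive children.
\end{definition}

In the next three lemmas, $t\le C/8$, the cell $U$ is $t$-inner, and all witnesses are taken with respect to its landmark $y$.

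\begin{lemma}\label{lem:pairs}
There is a related pair and an unrelated pair of landmarks $w<y<w'$ in $U$ such that, for each pair, the smallest $A$-cell containing it has $\alpha\le t+30$.
\end{lemma}
\begin{proof}
Let $U'\ni y$ be the largest cell with $\alpha(U')\ge\alpha(U)+16$. Then $\alpha(U')\le t+30$. By (R2), there are sets $X,Y\subseteq A\cap U$, before and after $U'$, with $|X|=|Y|=\rk(X,Y)=12$. For $x\in X\cup Y$, let $P(x)$ be the largest cell containing $x$ but not $y$. It lies in $U\setminus U'$, and is shallow by (R1).

We draw $X$, $Y$, $y$ and the following vertices. If $P(x)$ contains a landmark, we choose one and call it $w(x)$. Otherwise we take a witness for the consecutive landmarks $b<x<b'$, which are in different atoms. In this drawing $f$, we arrange that every $x$ is drawn in the same $A$-cell as a landmark $w(x)$, this cell not containing $f(y)$.

In the first case, the probe at $w(x)$ lies in $P(x)$, and one of its halves is drawn between $f(w(x))$ and $f(y)$. So it has a short link in a cell which contains $f(w(x))$ but not $f(y)$. Replace $x$ by the end of this link which has the same sign as $x$ in $g$. This does not change the matrix of links between $X$ and $Y$. In the second case, let $\delta=f(b')-f(b)$, and consider the cells with length in $[\delta,8\delta)$. The one containing $f(x)$ also contains $f(b)$ or $f(b')$, and by Lemma~\ref{lem:close} it misses $f(y)$. Let $w(x)$ be $b$ or $b'$ accordingly.

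Let $Q$ be the $X\times Y$ matrix of the relation $f(w(x))\sim_Af(w(x'))$. It is also the matrix of $f(x)\sim_Af(x')$. Sorting by the signs of $f$, the matrix of links is a direct sum of two submatrices of $Q$. So $Q$ has rank at least $6$. At most four of the landmarks $w(x)$ are outside $U\setminus U'$: the first and last ones in $U'$, and the nearest one on each side of $U$. Deleting their rows and columns leaves rank at least $2$, hence both a $1$ and a $0$. The shallow cell $U'$ lies between the remaining row and column landmarks, so (F) gives the two pairs. The smallest cell containing either pair contains $U'$.
\end{proof}

\begin{lemma}\label{lem:consec}
The children of $U$ which contain landmarks are consecutive.
\end{lemma}
\begin{proof}
Call a cell \emph{occupied} if it contains a landmark. Let $U^*\subseteq U$ be the largest cell containing $y$ in which the child containing $y$ is next to an occupied child. The related pair of Lemma~\ref{lem:pairs} shows that $U^*$ exists and $\alpha(U^*)\le t+30$. So its children are shallow. Take the maximal run of consecutive occupied children of $U^*$ around $y$, and let $Z$ be the set of its landmarks. If $Z$ contains all the landmarks of $U$, we are done.

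Otherwise, say that the last landmark $q$ of $Z$ is followed by a landmark $q^+\in U$. By the maximality of the run and of $U^*$, the landmark $q^+$ is unrelated to every member of $Z$. Since the run has at least two children, $Z$ contains a walk from $q$ to $y$, of length at most $7$, in which every step goes to a neighbouring child. Draw this walk and a witness for $q,q^+$.

By (F), $f(q)\not\sim_Af(q^+)$. So the smallest $A$-cell $M$ containing these two points has a whole child between them, and $|M|\le8(f(q^+)-f(q))$. By Lemma~\ref{lem:close}, $f(y)\notin M$. Hence the walk has a step $ww'$ with $f(w)\in M$ and $f(w')\notin M$. As $f(w')\sim_Af(w)$, we get $f(w')\sim_Af(q^+)$, against (F).
\end{proof}

\begin{lemma}\label{lem:block}
Let $U$ be $t$-good. Then all its children $U_1,\dots,U_8$ contain landmarks. Let $p_i$ and $q_i$ be the first and last landmarks of $U_i$.
\begin{enumerate}
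\item There is a set $W(U)$ of at most $100R$ vertices such that, for every drawing of a superset of $W(U)$, there is an $A$-cell $M$ with this property: $f(p_i)$ and $f(q_i)$ lie in the $i$th child of $M$, within $|M|/1000$ of its left and right ends respectively.
\item The smallest $A$-cell containing $p_i$ and $q_i$ is $(t+3R)$-good.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:consec}, the landmarks of $U$ occupy $k\ge3$ consecutive children. Let $W(U)$ be the union of witnesses for the $k+1$ pairs of consecutive landmarks separated by an end of one of these children. Take a drawing of a superset.

By (F) and Lemma~\ref{lem:path}, any choice $x_1,\dots,x_k$ of one drawn landmark in each child is drawn in $k$ consecutive children of an $A$-cell $M$. Changing one $x_i$ keeps two others, so $M$ does not depend on the choice. In particular $f(y)\in M$, and each of the $k+1$ pairs is drawn at distance at most $|M|/1000$.

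Take $x_k$ to be the last landmark of $U$, and let $q^+$ be the next one. As $q^+\notin U$, it is related to all of the $x_i$ or to none. If $f(q^+)$ were in $M$, it would be in the same child as $f(x_k)$ or in the next one. It would then distinguish $x_{k-2}$ from $x_{k-1}$, or $x_{k-1}$ from $x_k$. So $f(q^+)\notin M$, and $f(x_k)$ is within $|M|/1000$ of the right end of $M$. The same holds on the left. Hence $k=8$, and statement 1 follows.

In every such drawing, $f(p_i)$ and $f(q_i)$ lie in the first and last children of a child of $M$. Thus
\begin{equation}\label{eq:far}
f(p_i)\not\sim_Af(q_i)\qquad\text{and}\qquad f(q_i)-f(p_i)>|M|/9.
\end{equation}
Let $U'$ be the smallest cell containing $p_i$ and $q_i$. Suppose that $\alpha(U')\ge\alpha(U_i)+R+4$. By (R2), there are sets $X,Y\subseteq A\cap U_i$ before and after $U'$, of size and rank $R$. Draw them with $W(U)$. The set $X$ lies between $p_i$ and the preceding landmark, so it is drawn within $|M|$ of $f(p_i)$. A short link between $X$ and $Y$ passes over $p_i$ and $q_i$, against~\eqref{eq:far}.

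So $\alpha(U')\le t+R+18$, and the children of $U'$ are shallow. By (F) and~\eqref{eq:far}, $p_i$ and $q_i$ belong to non-consecutive children of $U'$. It remains to find a landmark with $\beta\le t+2R$ in $U'$. If there is none, then $y\notin U'$, and Lemma~\ref{lem:close} gives a witness for $p_i,q_i$. Drawing it with $W(U)$ contradicts~\eqref{eq:far}.
\end{proof}

\begin{lemma}\label{lem:start}
There is a $3R$-good cell.
\end{lemma}
\begin{proof}
Each $J_i$ meets both layers, since otherwise Lemma~\ref{lem:cheap} gives a vertex of $J_i$ with $\alpha+\beta<2R+16$. So that lemma gives landmarks with $\beta\le2R+16$ in $J_1$, $J_3$ and $J_5$. Let $y$ be the one in $J_3$. It also gives $a\in A\cap J_2$ and $a'\in A\cap J_4$ with $\alpha\le2R+16$. Let $U$ be the largest $A$-cell containing $y$ but neither $a$ nor $a'$. Its parent contains $a$ or $a'$, so $U$ is $(2R+30)$-inner by (R1) and (R2). The smallest cell containing the unrelated pair of Lemma~\ref{lem:pairs} is $3R$-good.
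\end{proof}

\subsection{From good cells to a tiling}

Let $C\ge100R(d+1)$. Let $U_{0,0}$ be given by Lemma~\ref{lem:start}, and let $U_{n+1,8k},\dots,U_{n+1,8k+7}$ be the cells which Lemma~\ref{lem:block} gives inside $U_{n,k}$. For $n\le d$, the cells $U_{n,k}$ with $0\le k<8^n$ are $3R(n+1)$-good, and they partition the landmarks of $U_{0,0}$ from left to right.

For $0<k<8^n$, consider the vertices of $A$ between the last landmark of $U_{n,k-1}$ and the first landmark of $U_{n,k}$. Let $a_{n,k}$ be the first of them which minimises $\alpha$. It is a co-landmark, by (R3) applied to $U_{n,k-1}$. Note that $a_{n+1,8k}=a_{n,k}$. Two distinct such vertices are separated by a landmark, and a landmark belongs to no co-atom by (R2). So they are in different co-atoms, and their probes are joined or apart.

Let $n\ge1$, $n+s\le d$ and $0\le k<8^n-1$. Let $S_s(n,k)$ be the sequence in which $b_j$ is the first landmark of $U_{n+s,8^sk+j}$ and $a_j=a_{n+s,8^sk+j}$, with the index ranges of a scan of order $s$.

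\begin{lemma}\label{lem:scans}
Every $S_s(n,k)$ is a scan of order $s$.
\end{lemma}
\begin{proof}
Condition (S1) holds by the construction of the cells. Condition (S2) for order $s$ is condition (S2) for sequences $S_1(n+s-1,k')$. So it is enough to treat $s=1$, which we do by induction on $n$.

Let $U=U_{n,k}$ and $U'=U_{n,k+1}$, and let $P$ and $P'$ be the cells of the form $U_{n-1,i}$ which contain them. Draw $S_1(n,k)$ together with $W(U)$, $W(U')$, $W(P)$ and $W(P')$. If $P\ne P'$, also draw the scan of order $1$ for $P,P'$, which exists by induction. Lemma~\ref{lem:block} gives cells $M(U)$, $M(U')$, $M(P)$ and $M(P')$. The positions of the first and last landmarks of $U$ show that $M(U)$ is the corresponding child of $M(P)$, and likewise for $U'$. If $P\ne P'$, then $M(P)$ and $M(P')$ are adjacent and of equal length by Lemma~\ref{lem:scan}.

In all cases, $M(U)$ and $M(U')$ are adjacent cells $[x,x+8\ell)$ and $[x+8\ell,x+16\ell)$. By Lemma~\ref{lem:block}, the two landmarks around $a_j$ are drawn within $\ell/100$ of $x+j\ell$, hence so is $a_j$. Thus $a_4,\dots,a_{11}$ are drawn in the eight children of the $B$-cell of length $8\ell$ which starts at $x+24\ell/7$. Lemma~\ref{lem:read} gives (S2).
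\end{proof}

\begin{theorem}\label{th:bounded}
If $\cT$ is not solvable, then $\cK(\cT)$ has bounded NLC-width.
\end{theorem}
\begin{proof}
Suppose that there is no tiling of depth $D$. Let $d=D+r+1$ and $C=100R(d+1)$. By Lemma~\ref{lem:split}, it is enough to show that no graph of $\cK(\cT)$ is $C$-solid.

Suppose that one is. For $n\le d-2$, give the place $(n,k)$ the bit $1$ iff the probes at $a_{n+2,64k+6}$ and $a_{n+2,64k+9}$ are joined. The word of a place is the sequence of bits of its descendants $m$ levels below. For $1\le n\le D+1$, the scan $S_r(n,k)$ shows exactly the words of $(n,k)$, of $(n,k+1)$ and of their children. All these scans are legal, so the words are codes of tiles satisfying $\hor$ and $\ver$. The place $(1,0)$ and its descendants then carry a tiling of depth $D$, a contradiction.
\end{proof}

\section{Undecidability}\label{sec:undec}

\subsection{Forgetting the layers}

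In a locally drawable graph, $A$ has no triangle and $B$ has no stable set of size three. Such a sparse--dense partition is almost unique~\cite{FHKM}. This allows the following variant of a theorem of Zverovich~\cite{Zverovich}.

\begin{lemma}\label{lem:forget}
Let $\cK$ be a class of locally drawable graphs defined by forbidden induced layered subgraphs with at most $h$ vertices, $h\ge3$. Call a partition $(A,B)$ of a graph \emph{valid} if it gives a member of $\cK$. Then every minimal graph with no valid partition has at most $h^{13}$ vertices.
\end{lemma}
\begin{proof}
If $(A,B)$ and $(A',B')$ are valid, then $A\cap B'$ and $A'\cap B$ have no triangle and no stable triple. So the two partitions differ on at most $5+5$ vertices.

Let $G$ be minimal with no valid partition, and let $v$ be a vertex. Extend a valid partition of $G-v$ arbitrarily to a partition $\pi$ of $G$. For $S\subseteq V$, choose a set $Z_S$ which induces a forbidden layered graph once the vertices of $S$ change layer in $\pi$. Build a tree with root $\emptyset$, in which a set $S$ with $|S|<11$ has the children $S\cup\{z\}$ for $z\in Z_S\setminus S$. The union $Z$ of the sets $Z_S$ over this tree has at most $h^{13}$ vertices.

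Suppose that $G[Z]$ has a valid partition. It differs from $\pi$ on a set $Y$ of at most $11$ vertices. Take a maximal node $S\subseteq Y$. The set $Z_S$ must meet $Y\setminus S$, so $S$ has a child contained in $Y$, a contradiction. Hence $G=G[Z]$.
\end{proof}

\subsection{Finitely defined classes}

\begin{theorem}\label{th:main}
Given a finite set $\cF$ of graphs, it is undecidable whether $\Free(\cF)$ has bounded NLC-width. The same holds for clique-width and rank-width.
\end{theorem}
\begin{proof}
Given a tile set $\cT$, compute the forbidden layered subgraphs of $\cK(\cT)$, and let $h\ge3$ bound their sizes. Let $\cF$ be the set of graphs with at most $h^{13}$ vertices and no valid partition. By Lemma~\ref{lem:forget}, $\Free(\cF)$ consists of the underlying graphs of $\cK(\cT)$. By Theorems~\ref{th:unbounded} and~\ref{th:bounded}, it has bounded NLC-width iff $\cT$ is not solvable. Theorem~\ref{th:kari} concludes.
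\end{proof}

\begin{corollary}
There is no computable function $\varphi$ such that $\Free(\cF)$ has NLC-width at most $\varphi(\cF)$ whenever its NLC-width is bounded.
\end{corollary}
\begin{proof}
Otherwise, given $\cT$, compute $\cF$ as above. Search in parallel for a depth with no tiling and for a graph of $\Free(\cF)$ with NLC-width larger than $\varphi(\cF)$. Exactly one search succeeds, and this decides solvability.
\end{proof}

\begin{corollary}
There is a finite set $\cF$ such that $\Free(\cF)$ has unbounded rank-width, while its $n$-vertex graphs have rank-width $O(\log n)$.
\end{corollary}
\begin{proof}
Take a solvable tile set. A $100R(d+1)$-solid graph has $8^d$ disjoint cells containing landmarks. So Lemma~\ref{lem:split} applies with $C=O(\log n)$.
\end{proof}

\newpage
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{subsection}{0}

\subsection{Proof of Lemma~\ref{lem:half}}

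\begin{proof}
We follow Pouzet's argument~\cite{Pouzet} to show that there are finitely many minimal layered graphs with no $A$-drawing. Pairs inside $B$ play no role, so we assume that $B$ has no link.

Suppose that $G_1,G_2,\dots$ are minimal, of increasing sizes, each with at least two vertices. Choose $v_i\in V(G_i)$; we may assume that all the $v_i$ are in the same layer. Describe an $A$-drawing of $G_i-v_i$ by a term. Its leaves are the vertices, labelled by their layer, their sign and their adjacency to $v_i$. Its internal nodes are the cells with at least two non-empty children, labelled by the set of numbers of these children. The signature is finite. By Kruskal's theorem~\cite{Kruskal}, for some $i<j$ the $i$th term embeds in the $j$th, preserving labels, least common ancestors and the order of children. Then $G_i$ is isomorphic to a proper induced subgraph of $G_j$, a contradiction. The proof for $B$ is the same, with the value of $\theta$ added to the label of each cell.

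Let $h_1$ bound the sizes of these minimal graphs. A graph as in the statement has an $A$-drawing $g$ and a $B$-drawing $g'$. Order $A$ by $g$, order $B$ by $g'$, and order mixed pairs by $\prec$. Every triple is ordered as in $g$ or as in $g'$, so this is a linear order. Finally, in $g$, move the vertices of $B$ between consecutive vertices of $A$ so that they follow this order. Do the same for $A$ in $g'$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}

\begin{proof}
Let $G_n$ be drawn on the points $i/n$, $0\le i<n$, with layers and signs following the cycle $(A,+),(B,+),(A,-),(B,-)$. Suppose that $G_n$ is NLC-$k$, where $n$ is large in terms of $k$. Let $X$ be given by Lemma~\ref{lem:nlc}.

A \emph{break} is a pair of consecutive points with exactly one in $X$. Among $4k+1$ disjoint breaks, $2k+1$ have their vertex of $X$ in the same layer. Taking every second one gives $k+1$ vertices of $X$, separated from each other by vertices of the other layer outside $X$. This contradicts $\nu(X)\le k$. So there are at most $8k$ breaks.

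Let $Q$ consist of their midpoints, $0$ and $1$, and let $s=2k+4$. One of the intervals $(\delta,\Delta]=(8^{-s(i+1)},8^{-si}]$, with $1\le i\le|Q|^2$, contains no distance between two points of $Q$. So $Q$ falls into clusters of diameter at most $\delta$, at distance more than $\Delta$ from each other. Between two consecutive clusters, the vertices are all in $X$ or all outside $X$. Both cases occur, since $|Q|\delta<1/10$. Hence there is $z\in Q$ such that $(z-\Delta,z-\delta)$ and $(z+\delta,z+\Delta)$ lie in $[0,1)$, the vertices of one being in $X$ and those of the other outside $X$.

Let $\lambda$ be one of the $2k+2$ powers of $8$ in $[8^3\delta,\Delta]$. The ends of $A$-cells and of $B$-cells of length $\lambda$ are at distance at least $3\lambda/7$ from each other. So, for one of the two layers, $z$ lies in a child numbered $2,\dots,7$ of its cell of length $\lambda$. In this layer, choose a vertex $x_\lambda$ of sign $+$ in the preceding child and a vertex $y_\lambda$ of sign $-$ in the following child, both at distance more than $\delta$ from $z$.

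The same layer occurs for $k+1$ values of $\lambda$. For these values, $x_\lambda$ is linked to $y_{\lambda'}$ iff $\lambda\ne\lambda'$. Thus $\nu(X)\ge k+1$, a contradiction.
\end{proof}

\end{document}
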